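\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\ep{\varepsilon}
\def\bR{\mathbb{R}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\AVR}{AVR}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title{Ricci flows with pinched Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the finite-time singularities of closed Ricci flows satisfying $\Ric\ge(\ep R-K)g$, in every dimension $n\ge3$, for every $\ep>0$, and with no assumption on the Weyl tensor. Such a flow shrinks to a point, its diameter is comparable to $\sqrt{T-t}$, and all its Ricci curvatures are comparable to $(T-t)^{-1}$. After rescaling, it subconverges to a compact, possibly singular, Ricci shrinker. The proof yields two a priori estimates for Ricci pinched flows with a lower volume bound: an upper bound for the Ricci curvature and a Harnack inequality for the scalar curvature.
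\end{abstract}

\section{Introduction}

In \cite{Ham82}, Hamilton proved that the Ricci flow contracts a closed three-manifold of positive Ricci curvature to a round point. His argument has two halves. The first is pointwise: the pinching condition $\Ric\ge\ep Rg$ is preserved and improves. The second is global: the curvatures at different points become comparable, so that the whole manifold disappears at once. The extensions to higher dimensions \cite{Hui85,BW08,BS09,Bre08} impose conditions on the full curvature tensor, under which the scalar curvature controls the Weyl tensor. It is natural to ask whether Ricci pinching alone is enough for the second half.

One approach, suggested by Hamilton's theorem on pinched hypersurfaces \cite{Ham94}, is to show that a complete Ricci pinched manifold is compact or Ricci flat; see \cite{Ni25}. This holds in dimension three, by the work of Lott, Deruelle--Schulze--Simon and Lee--Topping (see \cite{LT25}). It also holds under PIC1 pinching \cite{DLSST26} and for K\"ahler manifolds of complex dimension at least two \cite{DJ26}. However, Yin \cite{Yin26} has constructed counterexamples in every dimension $n\ge4$, including four-dimensional ones with Euclidean volume growth. Yin also recovers the statement for Euclidean volume growth under the additional upper bound $\Ric\le(\frac12-\delta)Rg$. Thus a result for arbitrary pinching has to make real use of the flow.

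Deng, Wang and Zhang \cite{DWZ26} took a step in this direction. They showed that if a noncollapsed ancient Ricci pinched flow is noncompact, then its tangent flows at infinity are Ricci flat cones. Two obstacles separate this from the finite-time problem. A blow-up normalized by $|\Rm|$ may be Ricci flat, while one normalized by $R$ may be singular. Moreover, a Ricci flat cone retains no trace of the pinching, so the second alternative has to be analyzed at a finer level. In this paper we overcome both obstacles.

We allow an error term, so that pinching is required only where the curvature is large:
\begin{equation}\label{eq:pinch}
\Ric\ge(\ep R-K)g,\qquad \ep>0,\quad K\ge0.
\end{equation}
Throughout, $n\ge3$, and Ricci flows are complete and connected, with bounded curvature on compact time intervals. We always take $\ep\le\frac1{2n}$. This is no loss of generality for closed flows, nor when $K=0$ and $R\ge0$. Our main result is the following.

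\begin{Theorem}\label{thm:closed}
Let $(M^n,g_t)_{t\in[0,T)}$ be a Ricci flow on a closed manifold which becomes singular at time $T<\infty$. The following are equivalent.
\begin{enumerate}[(i)]
\item Condition \eqref{eq:pinch} holds on $M\times[0,T)$ for some $\ep>0$ and $K\ge0$.
\item There is a constant $C$ such that, for all $t$ close to $T$,
\[
\frac{g_t}{C(T-t)}\le\Ric_{g_t}\le\frac{C\,g_t}{T-t}\quad\text{on }M.
\]
\end{enumerate}
In this case we also have, for $t$ close to $T$,
\[
C^{-1}\le\frac{\diam(M,g_t)}{\sqrt{T-t}}\le C,\qquad C^{-1}\le\frac{|M|_{g_t}}{(T-t)^{n/2}}\le C,\qquad|\nabla R|\le CR^{3/2}.
\]
For any $t_i\nearrow T$, a subsequence of $(M,(T-t_i)^{-1}g_{t_i})$ converges in the Gromov--Hausdorff sense to a compact space which, outside a closed set of codimension at least four, is a smooth gradient shrinker with $\Ric\ge C^{-1}g$.
\end{Theorem}

The bounds for the scalar curvature and the diameter are Riemannian counterparts of Perelman's estimates on Fano manifolds \cite{ST08}. Positive Ricci curvature would not suffice, as the product of two round two-spheres of different radii shows. We stress that \eqref{eq:pinch} is a hypothesis on the whole flow. We do not claim that it is preserved when $n\ge4$, or that the limit is smooth.

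Theorem \ref{thm:closed} follows from an a priori estimate. Perelman \cite[11.6]{Per02} bounded curvature in terms of volume when the curvature operator is nonnegative. Here only the Ricci tensor is constrained.

\begin{Theorem}\label{thm:estimate}
Let $(M^n,g_t)_{t\in[0,T]}$ be a Ricci flow satisfying \eqref{eq:pinch}. Suppose that
\begin{equation}\label{eq:volume}
|B_t(y,r)|_{g_t}\ge vr^n\quad\text{for all }y\in M,\text{ all times }t,\text{ and all }r\le\varrho.
\end{equation}
Then
\[
|\Ric|\le C(n,\ep,v)\left(\frac1t+\frac1{\varrho^2}+K\right)\quad\text{on }M\times(0,T].
\]
\end{Theorem}

There is no such estimate for a single metric. Letting $\varrho\to\infty$ would contradict Yin's examples.

Perelman's argument relies on Hamilton's Harnack inequality, which implies that $tR$ is nondecreasing and which requires a sign on the full curvature tensor. Our main tool is a substitute for it. In its final form it reads as follows.

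\begin{Theorem}\label{thm:harnack}
In the setting of Theorem \ref{thm:estimate}, let $K=0$. There are $c,\beta>0$, depending only on $n,\ep,v$, such that
\[
t_2R(y,t_2)\ge c\min\left\{1,\ \Big(\frac{t_2}{t_1}\Big)^{\beta}t_1R(x,t_1)\right\}
\]
whenever $0<2t_1\le t_2\le\min\{T,\varrho^2\}$ and $d_{t_1}(x,y)\le\sqrt{t_2}$. In particular, $t_1R(x,t_1)\le Ct_2R(y,t_2)$.
\end{Theorem}

The closest earlier result that we know is in \cite[\S1.1]{DLSST26}. It gives $\liminf_{t\to\infty}tR(x,t)>0$ for immortal flows with $\Ric\ge0$, $\Ric(x,0)>0$ and $|\Rm|\le C/t$. That result needs neither pinching nor a volume bound, whereas ours needs no uniform bound on $|\Rm|$.

We record two consequences for flows on long time intervals. The first removes the Ricci flat cones from \cite[Theorem 1.5]{DWZ26} and describes the compact case. As in that paper, an ancient flow is called noncollapsed if its Nash entropy is bounded below.

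\begin{Corollary}\label{cor:ancient}
Let $(M^n,g_t)_{t\le0}$ be a noncollapsed ancient Ricci flow with $\Ric\ge\ep Rg$. Then either the flow is Ricci flat, or $M$ is closed and, for some constant $C$ and all $t\le0$,
\[
C^{-1}g_t\le(1+|t|)\Ric_{g_t}\le Cg_t,\qquad C^{-1}\le\frac{\diam(M,g_t)}{\sqrt{1+|t|}}\le C.
\]
\end{Corollary}

\begin{Corollary}\label{cor:immortal}
Let $(M^n,g_t)_{t\in[0,T)}$ be a maximal Ricci flow with $\Ric\ge\ep Rg$ at all times, and suppose that $g_0$ has positive asymptotic volume ratio. Then $T=\infty$. Either the flow is Ricci flat, or there is a constant $C$ such that, for each $x$, we have $C^{-1}\le tR(x,t)\le C$ for all large $t$.
\end{Corollary}

We do not decide here whether the last alternative can occur.

Let us explain the idea of the proof. The tensor $\frac12Rg-\Ric$ is divergence free. On a cone, a Pohozaev identity turns this fact and the pinching into a growth estimate: the integral of $R$ over a ball of radius $r$ grows strictly faster than $r^{n-2}$. The contracted Bianchi identity also underlies the rigidity results of \cite{Yin26}. For a single metric that is only close to a cone, the argument breaks down, because $R$ can concentrate near the singular set. Along a Ricci flow, $R$ is a supersolution of the heat equation, and we show that this makes the singular set removable. Consequently, large scalar curvature at one point forces positive Ricci curvature nearby at all larger scales and later times. This is incompatible with the almost conical geometry that is seen at most scales.

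The plan of the paper is as follows. In \S2, we fix notation and list the results that we quote. In \S3, we estimate distances and propagate lower curvature bounds. In \S4, we prove the growth estimate. In \S5, we prove Theorems \ref{thm:estimate} and \ref{thm:harnack}. In \S6, we prove Theorem \ref{thm:closed} and the corollaries.

\section{Preliminaries}

\subsection{Admissible flows}

Write $\Box=\partial_t-\Delta$. Given \eqref{eq:pinch}, set
\[
k:=3K,\qquad P:=\Ric+kg,\qquad p:=\tr P=R+nk.
\]
Since $\ep\le\frac1{2n}$, the trace of \eqref{eq:pinch} gives $R\ge-2nK$. It follows that
\begin{gather}
P\ge\ep pg,\qquad p\ge k,\qquad\Ric\ge-kg,\qquad|\Ric|\le2\sqrt n\,p,\label{eq:P}\\
0\le\Box p=2|\Ric|^2\le8np^2,\qquad\dv\big(\tfrac12pg-P\big)=0,\label{eq:box}\\
d_t\le e^{k(t-s)}d_s\quad\text{for }s\le t.\label{eq:upperdist}
\end{gather}
When $K=0$, we simply have $P=\Ric$ and $p=R$.

\begin{Definition}
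A Ricci flow is \emph{admissible at scale $\varrho$} if it satisfies \eqref{eq:pinch}, \eqref{eq:volume} and $k\varrho^2\le1$.
\end{Definition}

This notion is compatible with parabolic rescaling. In \S\S2--5, the numbers $n,\ep,v$ are fixed, flows are admissible at scale $\varrho$, and all times mentioned belong to the interval of definition. Unless stated otherwise, constants depend only on $n,\ep,v$ and on the indicated parameters. Differential inequalities for distance functions are understood in the barrier sense.

\subsection{Pseudolocality and the heat equation}

We use Perelman's pseudolocality theorem \cite[10.1]{Per02}, \cite{CTY11} in the following form. Its isoperimetric hypothesis is supplied by \cite{CM20}; see also \cite{TW15}.

\begin{Theorem}\label{thm:pseudo}
For $\alpha>0$ there is $\delta=\delta(n,\alpha)>0$ with the following property. If $\Ric_{g_s}\ge-\delta r^{-2}g_s$ and $|B_s(y,r)|\ge(1-\delta)\omega_nr^n$, then
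\[
|\Rm|\le\frac{\alpha}{t-s}\quad\text{on }B_t(y,\delta r)\quad\text{for }0<t-s\le\delta^2r^2.
\]
\end{Theorem}

We put $\delta_0:=\delta(n,1)$.

\begin{Lemma}\label{lem:local}
Let $A\ge1$ and suppose that $p\le A\ell^{-2}$ on $B_t(y,\ell)\times[t-\ell^2,t]$. There is $c=c(A)>0$ such that the following hold on $B_t(y,c\ell)$.
\begin{enumerate}[(a)]
\item If $p(y,t)\ge A^{-1}\ell^{-2}$, then $p(\cdot,t)\ge c\ell^{-2}$.
\item $p(\cdot,t)\ge c\,p(y,t-\ell^2/2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:P}, we have $|\Ric|\le C(A)\ell^{-2}$ on the given region, so the metrics are uniformly equivalent there. Choose a smooth domain between $B_t(y,\ell/2)$ and $B_t(y,\ell)$. Let $h$ solve the heat equation on it with the same initial and boundary values as $p$. By \eqref{eq:box} and the maximum principle, $h\le p\le e^{8nA}h$. The local gradient estimate and the local Li--Yau estimate of \cite[Theorems 2.2 and 2.7]{BCP10} require only a two-sided Ricci bound. Applied to $h$, they give (a) and (b), respectively.
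\end{proof}

\subsection{Noncollapsed limits of time-slices}\label{sec:limits}

Let $X$ be a pointed Gromov--Hausdorff limit of time-slices of flows that are admissible at scales $\varrho_i\to\infty$. Then $k_i\to0$, and we have the following facts.
\begin{enumerate}[(L1)]
\item Volumes converge to $n$-dimensional Hausdorff measure, and the splitting theorem holds for $X$ and its tangent cones. If the volume ratio at a point is independent of the radius, then $X$ is a metric cone with that vertex. A tangent cone which splits off $\bR^{n-1}$ is $\bR^n$. See \cite{CC96,CC97}.
\item For $\delta>0$ there is $c(\delta)>0$ such that each ball of radius $r$ in $X$ contains a ball of radius $cr$ whose volume is at least $(1-\delta)\omega_n(cr)^n$. The same holds in an admissible time-slice for $r\le\varrho$, and we may assume $k(cr)^2\le\delta$. This follows by compactness, since almost every point of a limit is regular \cite{CC97}.
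\item Let $\Sigma(X)$ be the closed set of points of volume density at most $1-\delta_0/2$. Inside any fixed ball, its $\lambda$-neighborhood has volume $O(\lambda^2)$ \cite{CJN21}. Logarithmic cutoffs therefore give Lipschitz functions $0\le\chi_j\le1$ which vanish near $\Sigma(X)$, tend to $1$ elsewhere, and satisfy $\nabla\chi_j\to0$ in $L^2_{\rm loc}(X)$.
\item The heat kernel of $X$ satisfies $H_t(x,y)\ge c(n)t^{-n/2}e^{-d^2(x,y)/3t}$ \cite{JLZ16}. By (L3), the set $\Sigma(X)$ has zero capacity, so $H$ is also the Dirichlet heat kernel of $X\setminus\Sigma(X)$.
\end{enumerate}

For a point $x$ of a time-slice, let $\mathcal V(r)\in(0,1]$ be the ratio of $|B(x,r)|$ to the volume of an $r$-ball in the simply connected space form with $\Ric=-kg$. It is nonincreasing in $r$. The pigeonhole principle and (L1) give one more fact.
\begin{enumerate}[(L5)]
\item Consider a sequence of pointed admissible time-slices, with scales $\sigma_i'\le\varrho_i$ and $\sigma_i/\sigma_i'\to0$. There are $\ell_i$ with $\sigma_i/\ell_i\to0$ and $\ell_i/\sigma_i'\to0$ such that the slices, rescaled by $\ell_i^{-1}$, subconverge to a metric cone based at its vertex.
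\end{enumerate}

\section{Distance estimates and lower curvature bounds}

\subsection{Distance distortion}

We have no uniform curvature bound at a general point. Nevertheless, Perelman's distance estimates need such a bound only near the endpoints, and pseudolocality provides it at some nearby point. Pseudolocality was used to control distances under a lower Ricci bound in \cite{TW15}.

For $\alpha\in(0,1]$, call $y'$ an \emph{$\alpha$-anchor} on $[s,s+\ell^2]$ if
\[
|\Rm|\le\frac\alpha{t-s}\quad\text{on }B_t\big(y',\sqrt{(t-s)/\alpha}\big)\quad\text{for }s<t\le s+\ell^2.
\]
If $y',z'$ are $\alpha$-anchors, then \cite[Lemma 8.3]{Per02} gives
\begin{align}
\Box\big(d_t(y',\cdot)+C_n\sqrt{\alpha(t-s)}\big)&\ge0\quad\text{outside }B_t\big(y',\sqrt{(t-s)/\alpha}\big),\label{eq:anchor1}\\
d_t(y',z')&\ge d_s(y',z')-C_n\sqrt{\alpha(t-s)}.\label{eq:anchor2}
\end{align}

\begin{Lemma}\label{lem:anchor}
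There is $\Gamma_\alpha\ge1$ such that, if $\ell\le\varrho/\Gamma_\alpha$, then every ball $B_s(y,\Gamma_\alpha\ell)$ contains an $\alpha$-anchor on $[s,s+\ell^2]$. Furthermore,
\begin{equation}\label{eq:lowerdist}
d_t\ge d_s-C\sqrt{t-s}\quad\text{on }M\times M,\quad\text{if }0\le t-s\le(\varrho/\Gamma_1)^2.
\end{equation}
\end{Lemma}

\begin{proof}
The first assertion follows from (L2) and Theorem \ref{thm:pseudo}. For the second, take $\ell=\sqrt{t-s}$ and choose $1$-anchors $y',z'$ for the two given points $y,z$. By \eqref{eq:upperdist}, the distances from $y$ to $y'$ and from $z$ to $z'$ are at most $e\Gamma_1\ell$ at both times. Now use \eqref{eq:anchor2} and the triangle inequality.
\end{proof}

\subsection{Spreading of a lower bound}

\begin{Lemma}\label{lem:spread}
Let $A\ge1$ and $\ell\le\varrho$. If $p(\cdot,s)\ge b$ on $B_s(y,\ell/A)$, then
\[
p(z,t)\ge c(A)\,b\quad\text{whenever}\quad d_s(y,z)\le A\ell,\quad \ell^2/A\le t-s\le A\ell^2.
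\]
\end{Lemma}

\begin{proof}
We first prove the following statement for a small constant $\theta_0$. If $r\le\varrho$, $0<\theta\le\theta_0$ and $p(\cdot,s)\ge b$ on $B_s(z,r)$, then
\begin{equation}\label{eq:step}
p(\cdot,s+\theta r^2)\ge c(\theta)\,b\quad\text{on }B_{s+\theta r^2}(z,3r).
\end{equation}
Here $c(\theta)$ depends only on a lower bound for $\theta$.

If $\theta_0$ is small, there is a $1$-anchor $z'\in B_s(z,r/4)$ on $[s,s+\theta_0r^2]$. Put
\[
\rho(t):=\frac r2+\frac{10(t-s)}{\theta r},\qquad\zeta:=\frac{d_t(z',\cdot)+C_n\sqrt{t-s}}{\rho(t)}.
\]
Let $\xi$ be a nonincreasing $C^2$ function which equals $1$ on $[0,\frac12]$, equals $(1-\zeta)^3$ just to the left of $1$, and vanishes on $[1,\infty)$. For small $\theta_0$, the set $\{\zeta\ge\frac12\}$ lies outside $B_t(z',\sqrt{t-s})$. Since $\rho\rho'\le105/\theta$, inequality \eqref{eq:anchor1} gives
\[
\Box\,\xi(\zeta)\le\rho^{-2}\Big(\frac{105}\theta|\xi'|-\xi''\Big)\le N(\theta)\,r^{-2}\xi(\zeta).
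\]
The last inequality holds because the bracket is nonpositive near $\zeta=1$. The maximum principle yields $p\ge be^{-N(t-s)/r^2}\xi(\zeta)$. At time $s+\theta r^2$ we have $\zeta\le\frac12$ on $B_t(z,3r)$, and \eqref{eq:step} follows.

To prove the lemma, take $r=\ell/A$. Divide $[s,t]$, and a minimizing $g_s$-geodesic from $y$ to $z$, into $J$ equal pieces. If $J=J(A)$ is large, each time step equals $\theta r^2$ with $A/J\le\theta\le\theta_0$. Also, by \eqref{eq:upperdist}, consecutive division points stay within distance $r$ of each other. Apply \eqref{eq:step} $J$ times.
\end{proof}

\subsection{Cones and lines}

\begin{Lemma}\label{lem:conesandlines}
Let $(M_i,g^i_t)$ be admissible at scales $\varrho_i\to\infty$, and suppose that $(M_i,g_0^i,y_i)\to(X,y)$.
\begin{enumerate}[(a)]
\item If $X$ is a cone with vertex $y$, then $\inf_{B_0(y_i,1)}p_i(\cdot,0)\to0$.
\item If $X$ contains a line and the flows are defined on $[0,1]$, then $\inf_{B_1(y_i,1)}p_i(\cdot,1)\to0$.
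\end{enumerate}
\end{Lemma}

\begin{proof}
If either conclusion fails, then by \eqref{eq:P} we have $\Ric\ge\kappa g$ on the ball in question, along a subsequence and for some $\kappa>0$. In case (a), the Bishop--Gromov inequality gives $|B_0(y_i,1)|\le(1-c(\kappa))2^n|B_0(y_i,\frac12)|$. This contradicts volume convergence.

In case (b), write $X=\bR\times Z$ and $y=(0,z)$. Fix a small $\alpha$ and then a large $L$. Choose $\alpha$-anchors $q_i^\pm$ on $[0,1]$ within distance $\Gamma_\alpha$ of points converging to $(\pm L,z)$. Consider the excess
\[
e_t:=d_t(\cdot,q_i^+)+d_t(\cdot,q_i^-)-d_t(q_i^+,q_i^-)\ge0.
\]
The product structure gives $\limsup e_0(y_i)\le\Gamma_\alpha^2/(L-\Gamma_\alpha)$. By \eqref{eq:upperdist} and \eqref{eq:anchor2},
\begin{equation}\label{eq:excess}
\limsup_{i\to\infty}e_1(y_i)\le\frac{\Gamma_\alpha^2}{L-\Gamma_\alpha}+C_n\sqrt\alpha.
\end{equation}

Now work at time $1$. On $B_1(y_i,\frac12)$, the distance $d$ to $q_i^\pm$ lies between $L/2$ and $2L$, by \eqref{eq:upperdist} and \eqref{eq:lowerdist}. The second variation formula along a minimizing geodesic $\gamma$ from $q_i^\pm$ gives
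\[
\Delta d\le\frac{n-1}d-\int_0^d\frac{\sigma^2}{d^2}\Ric(\gamma',\gamma')\,d\sigma\le\frac{2(n-1)}L+2Lk_i-\frac\kappa4.
\]
Hence $\Delta e_1\le-\kappa/4$ on this ball, for large $L$ and $i$. Since $\Delta d_1^2(y_i,\cdot)\le4n$ there, the maximum principle gives $e_1\ge\frac\kappa{32n}\big(\frac14-d_1^2(y_i,\cdot)\big)$. Thus $e_1(y_i)\ge\kappa/(128n)$, which contradicts \eqref{eq:excess}.
\end{proof}

\section{Growth of the scalar curvature}

Fix a space-time point $(x,s)$ and define the scale invariant quantity
\[
m(r):=r^2\inf_{B_{s+r^2}(x,2r)}p(\cdot,s+r^2).
\]
We shall show that $m$ grows like a positive power of $r$ as long as it is small. When $m$ is small, the flow is close to a static Ricci flat space, and at most scales this space is a cone. After dividing $P$ by its size, we obtain a pinched tensor on the regular part of the cone. The heat equation allows us to integrate its Bianchi identity across the singular set.

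\subsection{Static limits}

\begin{Lemma}\label{lem:static}
Let $(M_i,g_t^i)_{t\in[0,T]}$ be admissible at scales $\varrho_i\to\infty$, and suppose that $(M_i,g_0^i,x_i)\to(X,o)$. Assume that $p_i(z_i,T)\le b_i\to0$ at points $z_i$ with $d_T(x_i,z_i)$ bounded. Then $\Omega:=X\setminus\Sigma(X)$ is a smooth Ricci flat manifold. After passing to a subsequence, the flows converge smoothly on compact subsets of $\Omega\times(0,T)$ to the static flow. On each such subset, $p_i\le Cb_i$ with $C$ independent of $i$.
\end{Lemma}

\begin{proof}
In this proof, constants may depend on the points and times under consideration. By \eqref{eq:upperdist} and \eqref{eq:lowerdist}, we may assume that the distances $d_t^i$ converge locally uniformly to pseudo-distances $d_t$ on $X$, which are continuous and nonincreasing in $t$. The associated metric space $X_t$ is the limit of the time-$t$ slices. Call $(y,t)\in X\times[0,T)$ \emph{regular} if the image of $y$ in $X_t$ lies outside $\Sigma(X_t)$.

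\medskip
\noindent\textbf{Step 1.} \emph{The regular points form an open set. Near each of them, at positive times, the convergence is smooth and $p_i\le Cb_i$.}

Let $(y,t)$ be regular and let $y_i\to y$. For some $r>0$ and all large $i$, the ball $B_t(y_i,r)$ has volume ratio greater than $1-\delta_0/2$. Suppose first that $t>0$. By \eqref{eq:lowerdist}, this ball is contained in $B_{t-\sigma}(y_i,r+C\sqrt\sigma)$. Since $R\ge-nk_i$, the latter ball has volume ratio greater than $1-\delta_0$ for small $\sigma$. Theorem \ref{thm:pseudo} then bounds the curvature on a fixed two-sided parabolic neighborhood of $(y_i,t)$. If $t=0$, it gives such bounds at all nearby points with positive time.

Wherever these bounds hold, Lemma \ref{lem:local}(b) followed by Lemma \ref{lem:spread} gives $p_i\le Cp_i(z_i,T)\le Cb_i$. In particular $\Ric\to0$. By Shi's estimates and \eqref{eq:volume}, the limit is locally a smooth static Ricci flat flow. Openness follows.

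\medskip
\noindent\textbf{Step 2.} \emph{If $t>0$ and $(y,t)$, $(z,t)$ are regular, then $d_s(y,z)$ is constant for $s$ near $t$.}

Take small balls $U_i,V_i$ of fixed radius about points converging to $y,z$, and put
\[
F_i(s):=\int_{U_i}\int_{V_i}d_s^i\,dg_t^i\,dg_t^i.
\]
By Step 1 and \cite[Lemma 8.3(b)]{Per02}, we have $|\partial_sd_s^i|\le C$ on $U_i\times V_i$ for $s$ in a fixed interval around $t$. The measures $dg_s^i$ and $dg_t^i$ are uniformly comparable on $U_i$ and $V_i$.

Fix such an $s$ and a small $\lambda>0$. By (L3), volume convergence and the segment inequality \cite{CC96}, the pairs in $U_i\times V_i$ whose minimizing $g_s^i$-geodesic comes $\lambda$-close to $\Sigma(X_s)$ have measure at most $C\lambda$ for large $i$. For almost every other pair, the geodesic $\gamma$ is unique and $\partial_sd_s^i=-\int_\gamma\Ric(\gamma',\gamma')$. This tends to zero uniformly, by Step 1. Letting $\lambda\to0$, we get $F_i'(s)\to0$. By dominated convergence, the limit of $F_i$ is constant. As $d_s$ is continuous and nonincreasing in $s$, the assertion follows.

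\medskip
\noindent\textbf{Step 3.} \emph{Every point of $\Omega\times[0,T)$ is regular.}

Let $y\in\Omega$. By Steps 1 and 2, we have $d_t=d_0$ on a fixed neighborhood of $y$ for all small $t$. By \eqref{eq:lowerdist}, the image of this neighborhood contains a ball about $y$ in $X_t$. Thus $X$ is smooth and Ricci flat near $y$.

Let $\bar B$ be a small closed convex geodesic ball about $y$, and let $t_*>0$ be maximal such that $\bar B\times[0,t_*)$ is regular. By Step 2, $d_{t_*}=d_0$ on $\bar B\times\bar B$. Hence a tangent cone of $X_{t_*}$ at any point of $\bar B$ contains an isometric copy of a closed half-space of $\bR^n$. It splits off $\bR^{n-1}$, so it is $\bR^n$ by (L1). If $t_*<T$, this shows that $\bar B\times\{t_*\}$ is regular, contrary to the maximality of $t_*$.

\medskip
Steps 1 and 3 prove the lemma.
\end{proof}

\subsection{Growth at an almost conical scale}

In the next lemma, $\mathcal V$ is the volume ratio at $x$ with respect to $g_s$.

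\begin{Lemma}\label{lem:growth}
There are $\Lambda\ge4$ and $\eta>0$ with the following property. If
\[
r\le\eta\varrho,\qquad m(r)\le\eta,\qquad\mathcal V(\eta r)-\mathcal V(r/\eta)\le\eta,
\]
then $m(\Lambda r)\ge2m(r)$.
\end{Lemma}

\begin{proof}
We shall choose $\Lambda$ at the end. Suppose that the assertion fails for a sequence $\eta_i\to0$. Normalize so that $s=0$ and $r=1$, and write $m_i$ for the value of $m(1)$ in the $i$-th flow. Then $0<m_i\to0$ and $m(\Lambda)<2m_i$. By (L1), the time-zero slices subconverge to a cone $(X,o)$. From now on, $r$ denotes the distance to $o$.

Apply Lemma \ref{lem:static} with $T=\Lambda^2$ and $b_i=m_i$. By \eqref{eq:P}, the quantities $\Ric_i/m_i$ and $k_i/m_i$ are locally bounded on $\Omega\times(0,\Lambda^2)$. The Ricci tensor solves the Lichnerowicz heat equation, which is linear. Hence $P_i/m_i$ subconverges smoothly to a tensor $Q$. Put $u:=\tr Q$ and $S:=\frac12ug-Q$. By \eqref{eq:P} and \eqref{eq:box},
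\begin{equation}\label{eq:linear}
\Box u=0,\qquad Q\ge\ep ug\ge0,\qquad\dv S=0,\qquad u(\cdot,1)\ge1\ \text{ on }B(o,1)\cap\Omega.
\end{equation}
A nonnegative solution of the heat equation dominates the Dirichlet solution. So (L4) gives
\begin{equation}\label{eq:super}
u(z,t')\ge\int_XH_{t'-t}(z,\cdot)\,u(\cdot,t)\qquad\text{for }z\in\Omega,\quad0<t<t'<\Lambda^2.
\end{equation}
In particular, $u$ is integrable on $B(o,L)\times[1,3]$ for every $L$.

\medskip
\noindent\textbf{Claim.} \emph{Let $Y=\psi(r)r\nabla r$, where $\psi$ is a compactly supported smooth function of $r^2$. Then}
\begin{equation}\label{eq:pohozaev}
\int_{3/2}^2\int_X\langle S,\nabla Y\rangle=0.
\end{equation}

\noindent\emph{Proof of the claim.} On $\Omega$ we have $\nabla(r\nabla r)=g$, so $Y$ and $\nabla Y$ are bounded. Let $\chi_j$ be the cutoffs from (L3), and fix $L>0$. The function $(2L-u)_+$ is a bounded subsolution of the heat equation on $\Omega$. The Caccioppoli inequality, with $\chi_j$ included in the cutoff, shows that its gradient is locally square integrable across $\Sigma(X)$.

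Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(u)=\min\{1,(2-u/L)_+\}$. Then
\[
0\le\Phi(u)\le\min\{u,2L\},\qquad|\nabla\Phi(u)|\le|\nabla(2L-u)_+|,\qquad\Box\Phi(u)=L^{-1}|\nabla u|^2\mathbf 1_{\{L<u<2L\}}.
\]
Let $W=B(o,r_1)\times[\frac32,2]$, where the ball contains the support of $Y$. Choose a smooth function $\varphi(r^2,t)\ge0$ with compact support in $X\times(1,3)$ and equal to $1$ on $W$. Test the last equation against $\chi_j\varphi$ and let $j\to\infty$. The terms containing $\nabla\chi_j$ tend to zero, and we obtain
\[
\frac1L\iint_{W\cap\{L<u<2L\}}|\nabla u|^2\le\iint u\,|\partial_t\varphi+\Delta\varphi|=:E<\infty.
\]
Here $E$ does not depend on $L$. Since $u$ is integrable on $W$, it follows that
\begin{equation}\label{eq:gradient}
\iint_{W\cap\{L<u<2L\}}|\nabla u|\le\Big(EL\,\big|W\cap\{u>L\}\big|\Big)^{1/2}\longrightarrow0\quad\text{as }L\to\infty.
\end{equation}

Now test $\dv S=0$ against $\chi_j\Phi'(u)Y$. Since $|S|\le C(n)u$, the tensor $\Phi'(u)S$ is bounded, so the term containing $\nabla\chi_j$ again tends to zero. This leaves
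\[
\left|\iint_W\Phi'(u)\langle S,\nabla Y\rangle\right|\le C(n)\sup|Y|\iint_{W\cap\{L<u<2L\}}|\nabla u|.
\]
The claim follows from \eqref{eq:gradient} and dominated convergence.

\medskip
We return to the lemma. The constants below do not depend on $\Lambda$. Put
\[
a:=\frac{n-2}{1-2\ep}>n-2.
\]
By \eqref{eq:linear}, we have $\tr S=\frac{n-2}2u$ and $S\le(\frac12-\ep)ug$. Thus, if $\psi'\le0$,
\[
\langle S,\nabla Y\rangle=\psi\tr S+r\psi'S(\nabla r,\nabla r)\ge\big(\tfrac12-\ep\big)u\,(a\psi+r\psi').
\]
Take $\psi=(1+r^2)^{-a/2}\phi(r/\Lambda)$, where $\phi$ is a smooth nonincreasing function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Then
\[
a\psi+r\psi'=a(1+r^2)^{-a/2-1}\phi+(1+r^2)^{-a/2}\frac r\Lambda\phi'\ge c\,\mathbf 1_{B(o,1)}-C\Lambda^{-a}\mathbf 1_{B(o,\Lambda)}.
\]
By \eqref{eq:pohozaev}, and then \eqref{eq:linear}, \eqref{eq:super} and (L4),
\[
\int_{3/2}^2\int_{B(o,\Lambda)}u\ge c\Lambda^a\int_{3/2}^2\int_{B(o,1)}u\ge c\Lambda^a.
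\]
Using \eqref{eq:super} and (L4) once more, we get $u(\cdot,\Lambda^2/2)\ge c\Lambda^{a-n}$ on $B(o,\Lambda)\cap\Omega$.

By (L2) and volume comparison, this set contains a closed ball of radius $c\Lambda$, on which the convergence is smooth. So, for large $i$, we have $p_i\ge c\Lambda^{a-n}m_i$ on a ball of radius $c\Lambda$ at time $\Lambda^2/2$. Lemma \ref{lem:spread} with $\ell=\Lambda$, together with \eqref{eq:lowerdist}, gives
\[
m(\Lambda)\ge c\Lambda^{a-(n-2)}m_i.
\]
This is a contradiction once $\Lambda$ is chosen so that $c\Lambda^{a-(n-2)}\ge2$.
\end{proof}

\subsection{Persistence of large curvature}

We may assume that $\eta\le1/(2\Gamma_1)$. Define $\beta>0$ by $\Lambda^{2\beta}=2$.

\begin{Proposition}\label{prop:growth}
If $2r\le r'\le\eta\varrho$, then $m(r')\ge c\min\{1,(r'/r)^{2\beta}m(r)\}$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:spread} and \eqref{eq:lowerdist}, there is $c_1\in(0,1)$ such that
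\begin{equation}\label{eq:crude}
m(\sigma')\ge c_1m(\sigma)\quad\text{if }2\sigma\le\sigma'\le\min\{2\Lambda\sigma,\eta\varrho\}.
\end{equation}
Put $r_j=\Lambda^jr$, and let $J$ be the largest integer with $2r_J\le r'$. Since $\mathcal V$ is monotone, its hypothesis in Lemma \ref{lem:growth} fails for at most $N=N(\eta,\Lambda)$ of the scales $r_j$. For every other $j<J$, we have
\[
m(r_{j+1})\ge\min\{2m(r_j),c_1\eta\}.
\]
Indeed, use Lemma \ref{lem:growth} if $m(r_j)\le\eta$, and \eqref{eq:crude} otherwise. Using \eqref{eq:crude} at the exceptional scales, we obtain $m(r_J)\ge c_1^N\min\{2^{J-N}m(r),c_1\eta\}$. A last application of \eqref{eq:crude} passes from $r_J$ to $r'$.
\end{proof}

The point of the next statement is that $p(y,t)$ may be much larger than $r^{-2}$, and may be large only on a very small set.

\begin{Proposition}\label{prop:persist}
For $A\ge1$ there is $c=c(A)>0$ with the following property. Suppose that the flow is defined on $[t-2r^2,t']$, where $r\le c\varrho$ and $r^2/A\le t'-t\le Ar^2$. If $p(y,t)\ge r^{-2}$, then
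\[
p(\cdot,t')\ge cr^{-2}\quad\text{on }B_{t'}(y,Ar).
\]
\end{Proposition}

\begin{proof}
Start with $(y_0,t_0)=(y,t)$, and write $\ell_j=p(y_j,t_j)^{-1/2}$. If $p>4\ell_j^{-2}$ at some point of $B_{t_j}(y_j,\ell_j)\times[t_j-\ell_j^2,t_j]$, call that point $(y_{j+1},t_{j+1})$. Then $\ell_{j+1}<\ell_j/2$, and the process stops because the curvature is bounded. It ends at a point $(x,s)$ and a scale $\ell\le r$ with
\[
t-2r^2\le s-\ell^2<s\le t,\qquad d_t(x,y)\le4r.
\]
By Lemma \ref{lem:local}(a), $p(\cdot,s)\ge c\ell^{-2}$ on $B_s(x,c\ell)$.

Let $r'^2=(t'-s)/2$, so that $r'$ is comparable to $r$. If $r'<2\ell$, then $\ell$ is also comparable to $r$, and we conclude by Lemma \ref{lem:spread} and \eqref{eq:lowerdist}. Otherwise, consider the function $m$ based at $(x,s)$. Lemma \ref{lem:spread} gives $m(\ell)\ge c$, so $m(r')\ge c$ by Proposition \ref{prop:growth}. Now apply Lemma \ref{lem:spread} from time $s+r'^2$ to time $t'$.
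\end{proof}

\section{The curvature estimate and the Harnack inequality}

We prove Theorem \ref{thm:estimate} by blowing up at an almost conical scale. Proposition \ref{prop:persist} forces the curvature to be small at earlier times. It remains to prevent large curvature from arriving from far away at the last moment. We do this first when the flow continues to exist afterwards, and then in general.

\subsection{The past of an almost conical time-slice}

\begin{Lemma}\label{lem:past}
Let $(M_i,g_t^i)_{t\in[-T_i,0]}$ be admissible at scales $\varrho_i$, with $T_i,\varrho_i\to\infty$. Suppose that $(M_i,g_0^i,x_i)$ converges to a cone based at its vertex. Then, for every $L>1$, $p_i\to0$ uniformly on $B_0(x_i,L)\times[-L,-1/L]$.
\end{Lemma}

\begin{proof}
Suppose that $p_i(y_i,t_i)\ge\kappa>0$ at points of this set, along a subsequence. Apply Proposition \ref{prop:persist} with $r=\kappa^{-1/2}$, $t'=0$ and a large $A$. It gives a positive lower bound for $p_i(\cdot,0)$ on $B_0(x_i,1)$ which is independent of $i$. This contradicts Lemma \ref{lem:conesandlines}(a).
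\end{proof}

\subsection{An estimate away from the final time}

\begin{Lemma}\label{lem:twosided}
For a flow on $[t_-,t_+]$, we have
\[
p(x,t)\,\min\{t-t_-,\ t_+-t,\ \varrho^2\}\le C.
\]
\end{Lemma}

\begin{proof}
Suppose not. After translating time and rescaling by (L5), we obtain flows on $[-T_i,T_i]$ with $T_i,\varrho_i\to\infty$ such that $p_i(x_i,0)\to\infty$ and $(M_i,g_0^i,x_i)$ converges to a cone $(X,o)$.

We claim that $p_i$ is uniformly bounded on $\{d_0(x_i,\cdot)=1\}\times[-1,0]$. Otherwise, along a subsequence, $p_i(y_i,t_i)\to\infty$ at points of this set. Then $t_i\to0$ by Lemma \ref{lem:past}, and we may assume that $y_i\to y\ne o$. Every tangent cone of $X$ at $y$ contains a line. Choose $r_i\to0$ so slowly that $|t_i|\le r_i^2$, $p_i(y_i,t_i)\ge r_i^{-2}$, and $(M_i,r_i^{-2}g_0^i,y_i)$ converges to such a tangent cone. Proposition \ref{prop:persist} gives
\[
p_i(\cdot,r_i^2)\ge cr_i^{-2}\quad\text{on }B_{r_i^2}(y_i,r_i).
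\]
After rescaling, this contradicts Lemma \ref{lem:conesandlines}(b). The claim follows.

Let $C_0\ge1$ be such a bound, and put $\theta=1/(16nC_0)$. By Lemma \ref{lem:past}, we have $p_i(\cdot,-\theta)\le C_0$ on $B_0(x_i,1)$ for large $i$. Apply the maximum principle to $\Box p_i\le8np_i^2$ on $B_0(x_i,1)\times[-\theta,0]$. It yields $p_i(x_i,0)\le2C_0$, a contradiction.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Replacing $\varrho$ by $\min\{\varrho,k^{-1/2}\}$, we may assume that the flow is admissible. By \eqref{eq:P}, it suffices to bound $wp$, where $w(t)=\min\{t,\varrho^2\}$.

Suppose that $\sup wp\to\infty$ along a sequence of flows. Choose $(x_i,t_i)$ where $wp$ is at least half of its supremum. Then $p_i\le4p_i(x_i,t_i)$ on $M_i\times[t_i-w(t_i)/2,t_i]$. Translate $t_i$ to $0$ and rescale by (L5). We arrive at the setting of Lemma \ref{lem:past}, with
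\[
q_i:=p_i(x_i,0)\to\infty,\qquad p_i\le4q_i\quad\text{on }M_i\times[-T_i,0].
\]
Lemma \ref{lem:twosided} also gives $p_i\le C/|t|$ on $M_i\times[-1,0)$. Writing $\tau=q_i^{-1}-t$, we therefore have
\[
p_i\le C_1/\tau\quad\text{on }M_i\times[-1,0].
\]
Put $\kappa=1/(200n)$. We drop the index $i$.

\medskip
\noindent\textbf{Claim.} \emph{There is $A$ with the following property. Suppose that $\tau_0\le1$ and that $p\le\kappa/\tau_0$ on $B_t(x,A\sqrt{\tau_0})$ at the time when $\tau=\tau_0$. Then $p\le4\kappa/\tau_0$ on $B_t(x,A\sqrt{\tau_0}/2)$ at all times $t\le0$ with $\tau_0/4\le\tau\le\tau_0$.}

\medskip
\noindent\emph{Proof of the claim.} Rescale so that $\tau_0=1$, and use the time variable $\sigma=1-\tau\in[0,\frac34]$. Then $p\le B:=4C_1$ everywhere, so the Ricci curvature is bounded. Put $\tilde d=(1+d_t^2(x,\cdot))^{1/2}$. Laplacian comparison and \cite[Lemma 8.3(b)]{Per02} give $\Box e^{\tilde d}\ge-N_0e^{\tilde d}$ for a constant $N_0$. Let
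\[
N=N_0+16nB,\qquad\varphi=Be^{N\sigma+\tilde d-A},\qquad h=2\kappa(1+\sigma)+\varphi.
\]
We have $p<h$ at $\sigma=0$ and outside a compact set. At a first point where $p=h$, we would have $\varphi\le B$ and
\[
2\kappa+16nB\varphi\le\Box h\le\Box p\le8np^2\le256n\kappa^2+16nB\varphi.
\]
This is impossible by the choice of $\kappa$. Hence $p<h$. On $B_t(x,A/2)$ we have $h\le\frac72\kappa+Be^{N+1-A/2}$, which is at most $4\kappa$ for large $A$. This proves the claim.

\medskip
By Lemma \ref{lem:past} and \eqref{eq:upperdist}, the hypothesis of the claim holds at $\tau_0=1$ for large $i$. Its conclusion at $\tau=\tau_0/4$ is its hypothesis at the next scale. Iterate until $\tau_0/4\le q_i^{-1}\le\tau_0$. We get $q_i=p_i(x_i,0)\le4\kappa/\tau_0\le4\kappa q_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Here $p=R$. By Theorem \ref{thm:estimate}, $R\le C/t_1$ on $M\times[t_1/2,2t_1]$. Put $s=3t_1/2$. Lemma \ref{lem:local}(b) gives $R(\cdot,s)\ge cR(x,t_1)$ on $B_s(x,c\sqrt{t_1})$. If $t_2\le16\eta^{-2}t_1$, Lemma \ref{lem:spread} finishes the proof.

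Otherwise, consider $m$ based at $(x,s)$, and take $r=\sqrt{t_1}$ and $r'=\eta\sqrt{t_2}/2$. Then $2r\le r'\le\eta\varrho$ and $s+r'^2\le t_2/2$. Lemma \ref{lem:spread} gives $m(r)\ge ct_1R(x,t_1)$. By Proposition \ref{prop:growth},
\[
m(r')\ge c\min\{1,(t_2/t_1)^\beta t_1R(x,t_1)\}.
\]
Apply Lemma \ref{lem:spread} from time $s+r'^2$ to time $t_2$. The last assertion of the theorem follows because $t_1R(x,t_1)\le C$.
\end{proof}

\section{Closed flows and flows on long time intervals}

Entropy bounds usually control the volume only of those balls on which the scalar curvature is already bounded. Under Ricci pinching this restriction disappears, and Theorem \ref{thm:estimate} applies up to the scale of the diameter.

\subsection{Volume from entropy}

Recall Perelman's functional
\[
\mu(g,\tau)=\inf_{\int\varphi^2=1}\int_M\Big(\tau\big(4|\nabla\varphi|^2+R\varphi^2\big)-\varphi^2\log\varphi^2\Big)-\frac n2\log(4\pi\tau)-n,
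\]
where $\varphi$ ranges over compactly supported Lipschitz functions.

\begin{Lemma}\label{lem:entropy}
Let $(M^n,g)$ be complete and satisfy \eqref{eq:pinch}. If $kr^2\le1$, $B(y,4r)\ne M$ and $\mu(g,r^2)\ge-Y$, then $|B(y,r)|\ge v(n,\ep,Y)\,r^n$.
\end{Lemma}

\begin{proof}
Scale so that $r=1$, and put $V=|B(y,2)|$. By \cite{CC96} there is a smooth cutoff $h$, equal to $1$ on $B(y,1)$ and supported in $B(y,2)$, with $|\nabla h|+|\Delta h|\le C(n)$. It vanishes on a unit ball centered at distance $3$ from $y$. Volume doubling and the Poincar\'e inequality on $B(y,4)$ therefore give $\int|\nabla h|^2\ge c(n)V$. By the Bochner formula and \eqref{eq:P},
\[
\int_M\big(|\nabla^2h|^2+\ep p|\nabla h|^2\big)\le\int_M\big((\Delta h)^2+k|\nabla h|^2\big)\le C(n)V.
\]
Take $\varphi=|\nabla h|/\|\nabla h\|_{L^2}$. Since $R\le p$, we have $\int(4|\nabla\varphi|^2+R\varphi^2)\le C(n,\ep)$. Jensen's inequality gives $-\int\varphi^2\log\varphi^2\le\log V$. Hence $-Y\le C(n,\ep)+\log V$, and we conclude by volume doubling.
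\end{proof}

\subsection{Estimates at the scale of the diameter}

Write $D(t)=\diam(M,g_t)$.

\begin{Proposition}\label{prop:diameter}
There is $C=C(n,\ep,Y)$ with the following property. Let $M$ be closed, put $D=D(t)$, and suppose that the flow satisfies \eqref{eq:pinch} on $[t-D^2,t]$, with $kD^2\le1$. Suppose also that $\mu(g_s,\tau)\ge-Y$ for all $s$ in this interval and all $\tau\le CD^2$. Then, at time $t$,
\[
C^{-1}\le D^{-n}|M|\le C,\qquad C^{-1}\le D^2p\le C,\qquad D^3|\nabla R|\le C.
\]
\end{Proposition}

\begin{proof}
Normalize so that $D=1$ and $t=0$. By \eqref{eq:upperdist}, $D(s)\ge\frac13$ on $[-1,0]$. By Lemma \ref{lem:entropy}, the flow is admissible at scale $\varrho=\frac1{30}$, with $v=v(n,\ep,Y)$. Theorem \ref{thm:estimate} gives $p\le C$ on $M\times[-\frac34,0]$. The metrics on this interval are therefore uniformly equivalent. Their diameters and volumes are bounded above and below.

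Test $\mu(g_{-1/2},\tau)$ with the constant function. This gives
\[
-Y\le\tau\max_MR(\cdot,-\tfrac12)+\log\frac{|M|_{g_{-1/2}}}{(4\pi\tau)^{n/2}}-n.
\]
For a sufficiently large $\tau=\tau(n,\ep,Y)$, we deduce that $\max R(\cdot,-\frac12)\ge1/\tau$. Lemma \ref{lem:local}(a) and Lemma \ref{lem:spread} then give $p(\cdot,0)\ge c$ on all of $M$.

Finally, if $\Box h=0$ for times $s'\ge s$, then $h^2+2(s'-s)|\nabla h|^2$ is a subsolution. Hence $|\nabla h|(\cdot,0)\le(2|s|)^{-1/2}\sup|h(\cdot,s)|$. Since $R$ and $\Box R$ are bounded on $[-\frac12,0]$, Duhamel's formula bounds $|\nabla R|(\cdot,0)$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
It is clear that (ii) implies (i). Assume (i). By Perelman's monotonicity \cite[\S3]{Per02}, there is $Y$ such that $\mu(g_t,\tau)\ge\mu(g_0,\tau+t)\ge-Y$ for all $t<T$ and $\tau\le1$.

We first show that $D(t)\to0$. If not, then $D$ is bounded below on $[0,T)$, by \eqref{eq:upperdist}. By Lemma \ref{lem:entropy}, the flow is admissible at a fixed scale. Theorem \ref{thm:estimate} bounds the Ricci curvature up to time $T$. By \v Se\v sum's theorem \cite{Ses05}, the flow extends beyond $T$, a contradiction.

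Thus Proposition \ref{prop:diameter} applies at all times close to $T$. Since $k$ is fixed and $D\to0$, \eqref{eq:P} shows that $R$ and all eigenvalues of $\Ric$ are comparable to $D^{-2}$. Consequently
\begin{equation}\label{eq:volODE}
-C\le\frac d{dt}|M|_{g_t}^{2/n}=-\frac2n|M|_{g_t}^{2/n-1}\int_MR\,dg_t\le-C^{-1}.
\end{equation}
The volume tends to zero, so $|M|_{g_t}^{2/n}$ and $D(t)^2$ are comparable to $T-t$. This proves (ii) and the other estimates.

For the last assertion we use \cite[Theorem 1.2]{Bam18}. It states that if $R\le C/(T-t)$ on a closed Ricci flow, then the pointed manifolds $(M,(T-t_i)^{-1}g_{t_i},x)$ subconverge to a gradient shrinker with singularities of codimension at least four, and that the convergence is smooth on the regular part. Our bounds on the diameter and on the Ricci curvature pass to this limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ancient}]
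By \cite{CMZ23}, the bound on the Nash entropy gives $\mu(g_t,\tau)\ge-Y$ for all $t\le0$ and $\tau>0$. If $M$ is noncompact, Lemma \ref{lem:entropy} shows that \eqref{eq:volume} holds for every $\varrho$, with a fixed $v$. Apply Theorem \ref{thm:estimate}, and let $\varrho\to\infty$ and the initial time tend to $-\infty$. We get $\Ric\equiv0$.

If $M$ is closed, Proposition \ref{prop:diameter} applies at every time, and so does \eqref{eq:volODE}. Hence $D(t)^2$ is comparable to $1+|t|$, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:immortal}]
The asymptotic volume ratio is constant along a Ricci flow with bounded curvature and $\Ric\ge0$ \cite{Yok08}. So \eqref{eq:volume} holds for every $\varrho$, with $v=\omega_n\AVR(g_0)$, and Theorem \ref{thm:estimate} gives $|\Ric|\le C/t$. A Ricci bound prevents the curvature from blowing up in finite time \cite{KMW16}, so $T=\infty$. If the flow is not Ricci flat, then $R(x_1,t_1)>0$ for some $x_1$ and $t_1>0$. For each $x$, Theorem \ref{thm:harnack} then gives $tR(x,t)\ge c$ for all large $t$.
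\end{proof}

\end{document}
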